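\documentclass[11pt]{article}
\usepackage[textwidth=6in,textheight=9in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{aside}[theorem]{Aside}
\newtheorem{para}[theorem]{}
\renewcommand{\labelenumi}{(\alph{enumi})}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\MT}{MT}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qal}{\mathbb{Q}^{\mathrm{al}}}

\begin{document}

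\title{Counting exceptions to the Mumford--Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Consider the principally polarized abelian varieties of dimension $g$
with simple adjoint Mumford--Tate group, Faltings height at most $T$, and field
of moduli of degree at most $T$. Their number grows at least exponentially with
$T$. I prove that the Mumford--Tate conjecture holds for all but at most
$T^{C(g)}$ of them. This follows from a specialization theorem for an arbitrary
abelian scheme: there are polynomially many subvarieties of the base, of
polynomial degree, such that each point of degree and logarithmic height at
most $T$ is Galois generic on one of them. The theorem extends to $\ell$-adic
monodromy groups the estimate of Masser for endomorphism rings.
\end{abstract}

\tableofcontents

\subsection*{Introduction}

An abelian variety over a number field has a Mumford--Tate group, defined by
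its Hodge structure, and an $\ell$-adic monodromy group, defined by the action
of the Galois group on its torsion points. The Mumford--Tate conjecture says
that the identity component of the second is obtained from the first by
extension of scalars. It has been proved under various conditions on the
dimension and the groups (\citealt{pink}; \citealt{vasiu}), and it is stable
under products (\citealt{commelin}), but it remains open (see \citealt{bbu},
\S 2.3). In this article I ask how often it can fail.

The usual answer comes from Hilbert's irreducibility theorem. In a family of
abelian varieties, the rational points at which the $\ell$-adic monodromy group
drops form a thin set (\citealt{serre}, 10.6; \citealt{noot}). When the base is
an open subset of an affine space, this saves a power of the exponential height
over the trivial count, but it still allows a number of exceptions that is a
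power of that height. When the base is a curve, there are only finitely many
such points of bounded degree (\citealt{ct}). Over a base of any dimension,
\citet{masser} obtained a very strong estimate for the points at which the
\emph{endomorphism ring} jumps: those of degree and logarithmic height at most
$T$ lie on a hypersurface of degree at most $T^{C}$. A counterexample to the
Mumford--Tate conjecture need not have any extra endomorphisms, or any extra
Hodge classes, and so it is not detected by this estimate, nor by the counting
theorems for periods in \citealt{binyamini}.

I prove (in \S 4) that Masser's estimate holds for the $\ell$-adic monodromy
group. The estimate is also polynomial in the degree of a variable subvariety
of the base, and so it can be iterated until only points are left. This gives
the following statement (Theorem \ref{mt}).

\begin{quote}
For each $g$ there is a constant $C$ such that, for all $T\geq2$, at most
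$T^{C}$ principally polarized abelian varieties of dimension $g$ with simple
adjoint Mumford--Tate group, Faltings height at most $T$, and field of moduli
of degree at most $T$ fail to satisfy the Mumford--Tate conjecture.
\end{quote}

\noindent The condition on the group holds, for example, whenever the geometric
endomorphism ring is $\Z$. Some condition is needed, because a single
counterexample would give many others on taking products. The bound is a power
of the \emph{logarithm} of the exponential height. It covers all number fields
of degree at most $T$, and all special subvarieties of the moduli space, at the
same time. The method falls short of the conjecture itself: it does not show
that the set of exceptions is empty, or even finite.

The proof runs as follows. At a point where the monodromy drops there is, for
every $\ell$, a Tate class that moves under the geometric monodromy (\S 2). Its
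reduction modulo $\ell$ lifts the point to a finite \'etale covering of the
base without enlarging the residue field. The covering carries functions whose
values have height polynomial in $\ell$ (\S 3). If we use $m$ primes at once,
then the heights only add, while the degrees of the coverings essentially
multiply (\S 1). For $m$ large there are enough functions to build one that is
too small at the lifted point to be nonzero.

The idea of counting points by lifting them to coverings of large degree, and
there applying a method in the style of \citet{bp}, is due to Ellenberg,
Lawrence, and Venkatesh (\citeyear{elv}); see also \citealt{bm}. They consider
integral points, and obtain bounds by an arbitrarily small power of the
exponential height. Here the coverings are allowed to grow with $T$, and the
use of several primes is what makes crude estimates for them sufficient.

\subsection*{Conventions}

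The algebraic closure of $\Q$ in $\C$ is denoted $\Qal$, and number fields are
subfields of it. Varieties are quasi-projective and, unless another field is
named, defined over $\Qal$. Each comes with an embedding in an affine or a
projective space, and its degree is that of its projective closure. For a point
$s$ of a variety $S$, $h(s)$ is the absolute logarithmic Weil height, and
\[
S(T)=\{s\in S(\Qal)\mid[\Q(s)\colon\Q]\leq T,\ h(s)\leq T\}.
\]
Always $T\geq2$, so that a constant factor can be absorbed into a power of $T$.
The letter $c$ denotes a positive constant that may change from one occurrence
to the next. It depends only on the fixed data (the integer $g$, the variety
$S$, and the local system or abelian scheme on $S$). For $x\in\C^{N}$, we set
$\|x\|=\max(1,|x_{1}|,\ldots,|x_{N}|)$, and similarly for other absolute
values. The open unit disk is $\Delta$.

For a free module $V$ of rank $2g$, we let
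\[
V^{\sharp}=\End(\End(V)).
\]
It is a representation of $\GL(V)$ of rank $t=(2g)^{4}$.

\section{Preliminaries}

\subsection{Orbits modulo several primes}

Let $P(X)=X^{g(2g-1)}\prod_{j=1}^{2g}(X^{j}-1)$, so that $P(\ell)$ is the order
of $\GL_{2g}(\F_{\ell})$.

\begin{lemma}
\label{gcd}Let $0<\varepsilon<1$. For a prime $\ell$ in $(L,2L]$, the number of
integers $\ell'$ in $(L,2L]$ such that $\gcd(P(\ell),P(\ell'))>L^{\varepsilon}$
is $o(L/\log L)$ as $L\rightarrow\infty$, uniformly in $\ell$.
\end{lemma}

\begin{proof}
The polynomial $P$ is a product of $q=g(2g+1)$ factors of the form $X$ or
$X^{j}-1$. For $\ell'$ as in the statement, there is one such factor $P_{0}$
and a divisor $e>L^{\varepsilon/q}$ of $P(\ell)$ such that $e$ divides
$P_{0}(\ell')$. By the divisor bound, there are at most $L^{o(1)}$ choices for
$e$. The polynomial $P_{0}$ has at most $4g$ roots modulo any prime power, and
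so, by the same bound, it has at most $L^{o(1)}$ roots modulo $e$. Each root
accounts for at most $L/e+1$ integers $\ell'$. The total is at most
$L^{1-\varepsilon/q+o(1)}$.
\end{proof}

Let $\Gamma$ be a subgroup of $\GL_{2g}(\Z)$ acting semisimply on $\Q^{2g}$,
and let $\Lambda=(\Z^{2g})^{\sharp}$. Then $\Gamma$ acts semisimply on
$\Lambda_{\Q}$, and so
\begin{equation}
\Lambda_{\Q}=\Lambda_{\Q}^{\Gamma}\oplus W_{\Q},\qquad
W=\Lambda\cap\sum\nolimits_{\gamma\in\Gamma}(\gamma-1)\Lambda_{\Q}.
\label{moving}
\end{equation}
I call $W$ the \emph{moving part} of $\Lambda$. It is saturated, and so
$W/\ell W\subset\Lambda/\ell\Lambda$ for all $\ell$.

\begin{proposition}
\label{orbits}For each $\kappa>0$ there exist integers $m$ and $L_{0}$,
depending only on $g$ and $\kappa$, with the following property. Let $L\geq
L_{0}$, and let $\Gamma$ be as above. Assume that
\begin{enumerate}
\item every element of $\Gamma$ is congruent to $1$ modulo $3$, and
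\item $\Gamma$ is generated by matrices whose entries have absolute value at
most $\exp(L^{1/4})$.
\end{enumerate}
Then there exist primes $\ell_{1},\ldots,\ell_{m}$ in $(L,2L]$ such that every
$(\xi_{1},\ldots,\xi_{m})\in\prod_{i}W/\ell_{i}W$ with all $\xi_{i}\neq0$ has a
$\Gamma$-orbit with at least $L^{\kappa}$ elements.
\end{proposition}

\begin{proof}
We may suppose that $W\neq0$. Let $r=2t$. Among the generators in (b) we can
choose $\gamma_{1},\ldots,\gamma_{r}$, possibly with repetitions, such that
\[
\bigcap\nolimits_{j}\Ker(\gamma_{j}-1)=\Lambda_{\Q}^{\Gamma},\qquad
\sum\nolimits_{j}(\gamma_{j}-1)\Lambda_{\Q}=W_{\Q}.
\]
Their matrices on $\Lambda$ have entries bounded by $\exp(cL^{1/4})$. By
Cramer's rule, $W_{\Q}$ is the kernel of an integer matrix $\Phi$ whose entries
satisfy a bound of the same form. Because of (a), no root of unity other than
$1$ is an eigenvalue of $\gamma_{j}$ on $\Lambda$, and so
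$\Ker(\gamma_{j}^{a}-1)=\Ker(\gamma_{j}-1)$ for all $a\geq1$.

Let $\delta=1/(2r+2)$. For integers $1\leq a_{1},\ldots,a_{r}\leq L^{\delta}$,
the map
\[
\xi\mapsto\bigl(\Phi\xi,\ (\gamma_{1}^{a_{1}}-1)\xi,\ \ldots,\
(\gamma_{r}^{a_{r}}-1)\xi\bigr)
\]
is injective on $\Lambda_{\Q}$ by (\ref{moving}). Choose a nonzero $t\times t$
minor of its matrix. This has absolute value at most $\exp(cL^{\delta+1/4})$,
and so it has at most $cL^{\delta+1/4}$ prime factors. Call a prime \emph{bad}
if it divides one of the chosen minors. There are at most
$cL^{(r+1)\delta+1/4}=cL^{3/4}$ bad primes. If $\ell$ is not bad, then all the
above maps are injective modulo $\ell$, and so each nonzero $\xi\in W/\ell W$
has period greater than $L^{\delta}$ under at least one of the $\gamma_{j}$.

Let $m'=\lceil(\kappa+1)/\delta\rceil$, $m=rm'$, and $\varepsilon=m^{-2}$. By
Lemma \ref{gcd} and the prime number theorem, for $L$ large we can choose
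successively primes $\ell_{1},\ldots,\ell_{m}$ in $(L,2L]$, none of them bad,
such that $\gcd(P(\ell_{i}),P(\ell_{i'}))\leq L^{\varepsilon}$ for $i\neq i'$.

Let $(\xi_{i})$ be as in the statement. There is an index $j$ and a set $I$ of
$m'$ indices such that, for $i\in I$, the period $p_{i}$ of $\xi_{i}$ under
$\gamma_{j}$ exceeds $L^{\delta}$. As $p_{i}$ divides $P(\ell_{i})$, the period
of $(\xi_{i})$ under $\gamma_{j}$ is at least
\[
\operatorname{lcm}(p_{i})_{i\in I}\geq
\frac{\prod_{i\in I}p_{i}}{\prod_{i<i'}\gcd(p_{i},p_{i'})}\geq
L^{m'\delta-1}\geq L^{\kappa}.\qedhere
\]
\end{proof}

\subsection{The monodromy of a subvariety}

For the rest of this section, $S$ is a smooth irreducible closed subvariety of
$\mathbb{A}^{N}$ of dimension $n$, where $0<n<N$.

\begin{para}
\label{open}Let $Y$ be an irreducible closed subvariety of $S$ of dimension
$e>0$ and degree at most $T$. Then $Y$ is the set of common zeros of finitely
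many polynomials of degree at most $T$, and there is a polynomial $D_{Y}$ of
degree at most $T$ such that
\[
Y^{\circ}=\{y\in Y\mid D_{Y}(y)\neq0\}
\]
is nonempty and smooth.
\end{para}

For the first statement, use the equations of the images of $Y$ under general
linear projections to $\mathbb{A}^{e+1}$. Such a projection is finite and
birational from $Y$ onto a hypersurface, and so it is an isomorphism over the
smooth locus of the hypersurface. Thus we can take for $D_{Y}$ the inverse
image of a nonzero partial derivative of the equation of the hypersurface.

\begin{proposition}
\label{generators}Let $\mathcal{V}$ be a local system of free $\Z$-modules of
rank $2g$ on $S(\C)$. For $Y$ as in (\ref{open}), the monodromy group of
$\mathcal{V}$ on $Y^{\circ}(\C)$ is generated, relative to a suitable basis, by
matrices whose entries have absolute value at most $\exp(cT^{2N})$.
\end{proposition}

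\begin{proof}
A semialgebraic triangulation of $S(\C)\subset\mathbb{R}^{2N}$ provides a
finite covering of it by contractible open semialgebraic sets $O_{i}$, namely,
the open stars of the simplices. Trivialize $\mathcal{V}$ on each $O_{i}$. The
sets $O_{i}\cap O_{j}$ have finitely many connected components, and so the
transition matrices lie in a finite set $\Theta\subset\GL_{2g}(\Z)$. None of
this depends on $Y$.

On taking a sum of squares of absolute values of equations for $Y$, we see that
$Y^{\circ}(\C)\cap O_{i}$ is defined by sign conditions on a bounded number of
real polynomials of degree at most $cT$. By the bound of Oleinik, Petrovsky,
Thom, and Milnor, it has at most $cT^{2N}$ connected components (\citealt{bpr},
Chapter 7). These components, for all $i$, form a covering of the connected
manifold $Y^{\circ}(\C)$ by $\mu\leq cT^{2N}$ connected open sets.

Form the graph having these open sets as vertices and the connected components
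of their pairwise intersections as edges. Each oriented edge is labelled by an
element of $\Theta$, and the monodromy group consists of the products of the
labels along the closed paths at a base vertex. On choosing a spanning tree, we
find that it is generated by products of at most $2\mu$ elements of $\Theta$.
\end{proof}

\subsection{Some complex analysis}

\begin{lemma}
\label{charts}For each $B\geq2$ there is a set of at most $cB^{n}$ holomorphic
maps $\psi\colon\Delta^{n}\rightarrow S(\C)$, with $\|\psi\|\leq e^{cB}$, such
that the sets $\psi(\frac{1}{2}\Delta^{n})$ cover $\{x\in S(\C)\mid\|x\|\leq
e^{B}\}$.
\end{lemma}

\begin{proof}
Choose a smooth projective compactification $\bar{S}$ of $S$ whose boundary is
a divisor with normal crossings and such that the embedding of $S$ extends to a
regular map $\bar{S}\rightarrow\mathbb{P}^{N}$. Because $S$ is closed in
$\mathbb{A}^{N}$, the boundary is the inverse image of the hyperplane at
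infinity. There are finitely many coordinate polydisks $\{|z_{i}|<1\}$ such
that the smaller polydisks $\{|z_{i}|<e^{-2}\}$ cover $\bar{S}(\C)$, and such
that on each of them the boundary is $z_{1}\cdots z_{r}=0$ (for some $r\geq0$)
and
\[
c^{-1}\prod\nolimits_{i\leq r}|z_{i}|^{-m_{i}}\leq\|x\|\leq
c\prod\nolimits_{i\leq r}|z_{i}|^{-m_{i}},\qquad m_{i}\geq1.
\]
If $\|x\|\leq e^{B}$, then $\log|z_{i}|\geq-B-c$ for $i\leq r$. We can
therefore take the maps
\[
u\mapsto(e^{a_{1}+u_{1}},\ldots,e^{a_{r}+u_{r}},u_{r+1},\ldots,u_{n}),
\]
where the $a_{i}$ run over the elements of $\frac{1}{2}\Z[\sqrt{-1}]$ with real
part in $[-B-c,-1]$ and imaginary part in $[0,7]$.
\end{proof}

\begin{lemma}
\label{growth}Let $b$ be a regular function on $S$, and let $\sigma\geq0$. If
$|b(x)|/\|x\|^{\sigma}$ is bounded on $S(\C)$, then $b$ is the restriction of a
polynomial of degree at most $\sigma+c$.
\end{lemma}

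\begin{proof}
Let $\tilde{S}$ be the normalization of the closure of $S$ in $\mathbb{P}^{N}$,
and let $x_{0}$ be the equation of the hyperplane at infinity. For
$j=\lceil\sigma\rceil$, the section $x_{0}^{j}b$ of $\mathcal{O}(j)$ is bounded
on $S(\C)$, and so it extends to $\tilde{S}$. The graded module
$\bigoplus_{j\geq0}H^{0}(\tilde{S},\mathcal{O}(j))$ is finitely generated over
the polynomial ring. Therefore $b=\sum p_{i}b_{i}$, where the $p_{i}$ are
polynomials of degree at most $j$ and the $b_{i}$ belong to a fixed finite set
of regular functions on $S$.
\end{proof}

The next lemma is a simple form of the auxiliary function of
\citet{waldschmidt}.

\begin{lemma}
\label{aux}There is a constant $c(n)$ with the following property. Let $Q\geq2$
and let $R$ be an integer with $c(n)Q^{n+1}\leq R\leq e^{Q}$. If
$\phi_{1},\ldots,\phi_{R}$ are holomorphic functions on $\Delta^{n}$ bounded by
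$e^{Q}$, then there exist $a_{j}\in\{-1,0,1\}$, not all zero, such that
$|\sum a_{j}\phi_{j}|\leq e^{-Q}$ on $\frac{1}{2}\Delta^{n}$.
\end{lemma}

\begin{proof}
The Taylor coefficients of any such sum are bounded by $e^{2Q}$. Let
$J=\lceil5Q\rceil+2n+1$. On $\frac{1}{2}\Delta^{n}$, the terms in which some
exponent is at least $J$ contribute at most $n2^{n-J}e^{2Q}\leq\frac{1}{2}
e^{-Q}$. It therefore suffices to make each of the remaining $J^{n}$
coefficients at most $2^{-n-1}e^{-Q}$. The disk of radius $e^{2Q}$ is a union
of at most $(2^{n+4}e^{3Q})^{2}$ sets of diameter at most $2^{-n-1}e^{-Q}$. If
$c(n)$ is large enough, then $2^{R}>(2^{n+4}e^{3Q})^{2J^{n}}$, and so two of
the $2^{R}$ sums with $a_{j}\in\{0,1\}$ have all these coefficients in the same
sets. Take their difference.
\end{proof}

\section{Galois generic points}

\subsection{Definition}

Let $B$ be an abelian variety over a finitely generated field of characteristic
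zero. We let $G_{\ell}(B)$ denote the identity component of the Zariski closure
of the image of the Galois group in $\GL(V_{\ell}B)$. It is unchanged by a
finite extension of the field, and so it is defined also for an abelian variety
over $\Qal$. For such a variety it is reductive (\citealt{faltings}, Satz 3).

\begin{para}
\label{connected}Let $B$ be an abelian variety over a number field $K$, and
suppose that the points of order $3$ on $B$ are rational over $K$. Then, for
every $\ell$, the image of $\Gal(\Qal/K)$ is contained in
$G_{\ell}(B)(\Q_{\ell})$.
\end{para}

This is well known (cf.\ \citealt{sz}). At a prime of good reduction not
dividing $3\ell$, the Frobenius endomorphism is congruent to $1$ modulo $3$ in
the endomorphism ring of the reduction. The same is then true of its
eigenvalues in the ring of algebraic integers, and so the group they generate
is torsion free. Hence the Frobenius element generates a connected algebraic
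group, and so lies in $G_{\ell}(B)$. Now apply the Chebotarev density theorem.

\medskip
Let $A$ be an abelian scheme of relative dimension $g$ over a variety $S$, and
let $Y$ be an irreducible closed subvariety of $S$. Choose models over a number
field, and let $A_{\eta}$ be the fibre of $A$ at the generic point of the model
of $Y$.

\begin{definition}
\label{generic}A point $s\in Y(\Qal)$ is \emph{Galois generic on} $Y$ if
$\dim G_{\ell}(A_{s})=\dim G_{\ell}(A_{\eta})$ for some prime $\ell$.
\end{definition}

Every point $s$ is Galois generic on $\{s\}$.

\begin{aside}
If the equality holds for one $\ell$, then it holds for all $\ell$
(\citealt{hui}; see also \citealt{cadoret}). Thus ``some'' can be replaced by
``every'' in the definition. We shall not need this.
\end{aside}

\subsection{The Tate classes at a point that is not generic}

\begin{para}
\label{product}Let $Y'$ be either a smooth open subvariety of $Y$ containing
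$s$, or a resolution of singularities of $Y$ with a chosen point over $s$. Let
$V=H_{1}(A_{s}(\C),\Z)$, let $\Gamma$ be the image of $\pi_{1}(Y'(\C),s)$ in
$\GL(V)$, and let $M$ be the identity component of the Zariski closure of
$\Gamma$ in $\GL(V_{\Q})$. The group $\Gamma$ acts semisimply on $V_{\Q}$, and
$M$ is semisimple (\citealt{hodge2}, 4.2.6, 4.2.9).

Over a large enough number field, the arithmetic fundamental group of $Y'$ is
the semidirect product of the geometric fundamental group with the Galois group
at $s$. Therefore $G_{\ell}(A_{s})$ normalizes the Zariski closure of $\Gamma$,
and
\[
G_{\ell}(A_{\eta})=M_{\Q_{\ell}}\cdot G_{\ell}(A_{s}).
\]
In particular, $s$ is Galois generic on $Y$ if and only if
$M_{\Q_{\ell}}\subset G_{\ell}(A_{s})$ for some $\ell$.
\end{para}

\begin{proposition}
\label{tate}Let $W$ be the moving part of $V^{\sharp}$ for $\Gamma$. If $s$ is
not Galois generic on $Y$, then, for every $\ell$, the group $G_{\ell}(A_{s})$
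fixes a nonzero element of $W\otimes\Q_{\ell}$.
\end{proposition}

\begin{proof}
Let $G=G_{\ell}(A_{s})$, and suppose that $G$ fixes no nonzero element of
$W\otimes\Q_{\ell}$. As $G$ normalizes the Zariski closure of $\Gamma$, it
preserves the decomposition (\ref{moving}). Hence every element of
$V^{\sharp}\otimes\Q_{\ell}$ fixed by $G$ is fixed by $M$.

Let $\mathfrak{e}=\End(V\otimes\Q_{\ell})$, let $\mathfrak{g}$ and
$\mathfrak{m}$ be the Lie algebras of $G$ and $M_{\Q_{\ell}}$, and let
$\mathfrak{z}$ be the centralizer of $\mathfrak{g}$ in $\mathfrak{e}$. Because
$G$ is reductive, there is a $G$-equivariant projector of $\mathfrak{e}$ onto
$\mathfrak{g}$. This is an element of $V^{\sharp}\otimes\Q_{\ell}$ fixed by
$G$, hence by $M$, and so $[\mathfrak{m},\mathfrak{g}]\subset\mathfrak{g}$.
Left multiplication on $\mathfrak{e}$ by an element of $\mathfrak{z}$ is also
fixed by $G$, hence by $M$, and so $[\mathfrak{m},\mathfrak{z}]=0$. By complete
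reducibility, the normalizer of $\mathfrak{g}$ in $\mathfrak{e}$ is
$\mathfrak{g}+\mathfrak{z}$. As $\mathfrak{m}$ is semisimple,
\[
\mathfrak{m}=[\mathfrak{m},\mathfrak{m}]\subset
[\mathfrak{m},\mathfrak{g}+\mathfrak{z}]\subset\mathfrak{g}.
\]
Thus $s$ is Galois generic on $Y$.
\end{proof}

\section{Functions on the torsion coverings}

Throughout this section, $A$ is an abelian scheme of relative dimension
$g\geq1$ over a variety $S$ over a number field $k$, and the following
condition holds:

\begin{quote}
(*) $S$ is a smooth geometrically irreducible closed subvariety of
$\mathbb{A}^{N}$ of dimension $n$, with $0<n<N$; the group scheme $A[3]$ is
constant; and there is a symmetric invertible sheaf $\mathcal{L}$ on $A$,
rigidified along the zero section, with sections $X_{0},\ldots,X_{\nu}$ that
define a closed immersion $A\rightarrow\mathbb{P}^{\nu}\times S$.
\end{quote}

\noindent For each integer $j$, there is a unique isomorphism
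$\rho_{j}\colon[j]^{\ast}\mathcal{L}\rightarrow\mathcal{L}^{j^{2}}$ compatible
with the rigidifications.

\subsection{The size of a function}

For a place $v$ of $k$, let $\C_{v}$ be the completion of an algebraic closure
of $k_{v}$, with the absolute value extending the usual real or $p$-adic
absolute value on $\Q$. Given a finite set $\Sigma$ of places containing the
infinite places, we set, for $s\in S(\C_{v})$,
\[
\lambda_{v}(s)=
\begin{cases}
\log\|s\|_{v}+1 & \text{if }v\in\Sigma,\\
\log\|s\|_{v} & \text{otherwise.}
\end{cases}
\]

\begin{para}
\label{duplication}For a suitable $\Sigma$, and for all $v$, all $s\in
S(\C_{v})$, and all points of $A_{s}(\C_{v})$,
\[
\left|\log\frac{\max_{i}|\rho_{2}([2]^{\ast}X_{i})|_{v}}
{\max_{i}|X_{i}^{4}|_{v}}\right|\leq c\lambda_{v}(s).
\]
\end{para}

Indeed, each of the two families of sections generates $\mathcal{L}^{4}$.
Because $A$ is proper over the affine variety $S$, the ring
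$\bigoplus_{j\geq0}H^{0}(A,\mathcal{L}^{4j})$ is finite over the
$\mathcal{O}(S)$-subalgebra generated by either family. Therefore each member
$\tau$ of one family satisfies an equation
$\tau^{r}+a_{1}\tau^{r-1}+\cdots+a_{r}=0$, in which $a_{j}$ is a form of degree
$j$ in the members of the other family with coefficients in
$k[x_{1},\ldots,x_{N}]$. These finitely many equations give the inequality, once
$\Sigma$ contains the places at which their coefficients are not integral. We
fix such a $\Sigma$.

\begin{definition}
Let $E$ be a finite \'etale $S$-scheme, and let $\sigma\geq0$. A regular
function $f$ on $E$ has \emph{size at most} $\sigma$ if
\[
\log|f(z)|_{v}\leq\sigma\lambda_{v}(s)
\]
for every place $v$ and every $z\in E(\C_{v})$, where $s$ is the image of $z$
in $S$.
\end{definition}

\begin{para}
\label{rules}If $f_{1},\ldots,f_{R}$ have size at most $\sigma$, then their
product has size at most $R\sigma$, and $\sum a_{j}f_{j}$ has size at most
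$\sigma+\log\sum|a_{j}|$ for any integers $a_{j}$, not all zero.
\end{para}

\begin{para}
\label{liouville}Let $f$ have size at most $\sigma$, let $s\in S(T)$, and let
$z$ be a point of $E$ over $s$ that is rational over $k(s)$. Then either
$f(z)=0$ or
\[
\log|f(z)|\geq-c\sigma T^{2}.
\]
\end{para}

In fact, $f(z)$ is an algebraic number of degree at most $[k\colon\Q]T$ and of
height at most $\sigma(T+|\Sigma|)$, and so this is Liouville's inequality.

\subsection{Functions that separate a fibre}

\begin{lemma}
\label{torsion}For each prime $\ell$, there are $(\nu+1)^{2}$ regular functions
on $A[\ell]$, of size at most $c\ell^{2}$, that together separate the points of
every geometric fibre of $A[\ell]\rightarrow S$.
\end{lemma}

\begin{proof}
The isomorphism $\rho_{\ell}$ and the rigidification trivialize
$\mathcal{L}^{\ell^{2}}$ on $A[\ell]$. Thus the sections
$X_{i}^{\ell^{2}-1}X_{j}$ become regular functions on $A[\ell]$. Their values
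at a point determine its image in $\mathbb{P}^{\nu}$, and so they separate the
points of each fibre.

To bound them, we use Tate's limit argument (cf.\ \citealt{zhang}, \S 2). Fix
$v$ and $s\in S(\C_{v})$. Let $\|\cdot\|_{0}$ be the metric on
$\mathcal{L}|A_{s}$ for which $\max_{i}\|X_{i}\|_{0}=1$ everywhere. Consider
the metrics whose logarithmic ratio to $\|\cdot\|_{0}$ is bounded, with the
supremum distance. For $j\geq2$, let $\theta_{j}$ be the operation that pulls a
metric back by $[j]$, transfers it by $\rho_{j}$, and takes the $j^{2}$th root.
The operation $\theta_{2}$ contracts distances by a factor $4$, and so it has a
unique fixed point $\|\cdot\|_{1}$. By (\ref{duplication}), the distance from
$\|\cdot\|_{1}$ to $\|\cdot\|_{0}$ is at most $c\lambda_{v}(s)$.

As $\theta_{\ell}$ commutes with $\theta_{2}$, it also fixes $\|\cdot\|_{1}$.
The norm $a$ of the rigidifying section at the origin satisfies $a=a^{4}$, and
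so equals $1$. Hence the trivialization of $\mathcal{L}^{\ell^{2}}$ at a point
of $A_{s}[\ell]$ is an isometry, and the value there of
$X_{i}^{\ell^{2}-1}X_{j}$ has absolute value
\[
\|X_{i}\|_{1}^{\ell^{2}-1}\|X_{j}\|_{1}\leq\exp(c\ell^{2}\lambda_{v}(s)).
\qedhere
\]
\end{proof}

Let $S_{\ell}$ be the $\GL_{2g}(\F_{\ell})$-torsor over $S$ of bases of
$A[\ell]$, and let $E_{\ell}$ be the finite \'etale $S$-scheme, of degree
$\ell^{t}$, whose fibre at $s$ is $A_{s}[\ell]^{\sharp}$. Then
\begin{equation}
E_{\ell}=\bigsqcup\nolimits_{U}S_{\ell}/U,\label{pieces}
\end{equation}
where $U$ runs over the stabilizers of a set of representatives for the orbits
of $\GL_{2g}(\F_{\ell})$ in $(\F_{\ell}^{2g})^{\sharp}$.

\begin{proposition}
\label{separate}For each prime $\ell$ and each $y\in S(\C)$, there is a regular
function on $E_{\ell}$, defined over $k$ and of size at most $\ell^{c}$, that is
injective on the fibre over $y$ of each piece $S_{\ell}/U$ in (\ref{pieces}).
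\end{proposition}

\begin{proof}
Let $q=P(\ell)\leq\ell^{4g^{2}}$. On evaluating the functions of Lemma
\ref{torsion} at the members of a basis, we get functions $f_{1},\ldots,f_{\mu}$
on $S_{\ell}$, where $\mu=2g(\nu+1)^{2}$, that separate the $q$ points over
$y$. For two of these points, there are fewer than $\mu$ integers $b$ such that
$f=\sum b^{j-1}f_{j}$ takes the same value at both. We can therefore choose
$1\leq b\leq\mu q^{2}$ so that $f$ is injective on the fibre.

For each $U$, the polynomials $\prod_{u\in U}(X-f(zu))$ attached to the
different $U$-orbits in the fibre are distinct, and so their values are
distinct at some integer $a$ with $0\leq a\leq q^{3}$. The function
$z\mapsto\prod_{u\in U}(a-f(zu))$ descends to $S_{\ell}/U$ and has the required
injectivity. By (\ref{rules}), its size is at most $cq\ell^{2}$.
\end{proof}

\section{The specialization theorem}

\subsection{Cutting down a subvariety}

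\begin{proposition}
\label{cut}Assume that $A/S$ satisfies (*). There is a constant $C$ with the
following property. For every $T\geq2$ and every irreducible closed subvariety
$Y$ of $S_{\Qal}$ of positive dimension and degree at most $T$, there is a
polynomial of degree at most $T^{C}$ that does not vanish identically on $Y$
but does vanish at every point of $Y\cap S(T)$ that is not Galois generic on
$Y$.
\end{proposition}

\begin{proof}
\emph{Choice of the constants.} Fix an integer $c_{1}\geq1$ with the following
property. For any integers $L\geq m\geq2$, any primes
$\ell_{1},\ldots,\ell_{m}\leq2L$, and any functions $f_{i}$ on $E_{\ell_{i}}$
as in Proposition \ref{separate}, the monomials
\begin{equation}
f_{1}^{j_{1}}\cdots f_{m}^{j_{m}},\qquad0\leq j_{i}<\ell_{i}^{t},
\label{monomials}
\end{equation}
have size at most $L^{c_{1}}$. This is possible because their size is at most
$m(2L)^{t+c}$. It is essential that $c_{1}$ does not depend on $m$. Put
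\[
\kappa=(n+1)(c_{1}+4)+1,
\]
and let $m$ be the integer that Proposition \ref{orbits} attaches to $\kappa$.
Finally, put
\[
L=\lceil T^{c_{2}}\rceil,\qquad Q=L^{c_{1}+4},\qquad R=L^{\kappa},
\]
where $c_{2}$ is a large constant. As $T\geq2$, we can make $L$ exceed any
given constant, and any given power of $T$, by increasing $c_{2}$. I use this
without further comment.

\emph{The covering.} Let $Y^{\circ}$ and $D_{Y}$ be as in (\ref{open}), and
choose $y\in Y^{\circ}(\Qal)$. Let $\Gamma$ be the monodromy group of
$Y^{\circ}(\C)$ on $H_{1}(A_{y}(\C),\Z)$. It acts semisimply by
(\ref{product}). It satisfies (a) of Proposition \ref{orbits} because $A[3]$ is
constant, and it satisfies (b) by Proposition \ref{generators}. Let
$\ell_{1},\ldots,\ell_{m}$ be the primes provided by Proposition \ref{orbits},
and let
\[
E=E_{\ell_{1}}\times_{S}\cdots\times_{S}E_{\ell_{m}}.
\]
This is a finite \'etale covering of $S$ of degree $d\leq(2L)^{mt}$. Call a
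connected component $Z$ of its restriction to $Y^{\circ}$ \emph{large} if it
has degree at least $R$ over $Y^{\circ}$.

Let $s$ be a point of $Y^{\circ}\cap S(T)$ that is not Galois generic on $Y$. I
claim that
\begin{equation}
s\text{ lifts to a point }z\in E(k(s))\text{ lying on a large component.}
\label{lift}
\end{equation}
Let $W_{s}$ be the moving part of $H_{1}(A_{s}(\C),\Z)^{\sharp}$. By
Proposition \ref{tate}, $G_{\ell_{i}}(A_{s})$ fixes an element of
$W_{s}\otimes\Z_{\ell_{i}}$ that is not divisible by $\ell_{i}$. By
(\ref{connected}), this element is fixed by $\Gal(\Qal/k(s))$. Its reduction is
a nonzero element $\xi_{i}$ of $W_{s}/\ell_{i}W_{s}\subset
A_{s}[\ell_{i}]^{\sharp}$, and so $z=(\xi_{1},\ldots,\xi_{m})$ is a point of
$E$ rational over $k(s)$. The degree of the component through $z$ is the number
of elements in the orbit of $z$ under the monodromy group. On transporting $z$
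along a path from $s$ to $y$ and applying Proposition \ref{orbits}, we find
that this is at least $R$.

\emph{The auxiliary functions.} Choose the functions $f_{i}$ as in Proposition
\ref{separate}, for the point $y$. Apply Lemma \ref{charts} with $B=T^{2}$, and
consider the pairs $(Z,\tilde{\psi})$ in which $Z$ is a large component and
$\tilde{\psi}\colon\Delta^{n}\rightarrow E(\C)$ is a holomorphic lifting of one
of the maps $\psi$. There are at most $cT^{2n}d^{2}$ such pairs. Fix one.

Being connected, $Z$ maps into a single piece (\ref{pieces}) of each
$E_{\ell_{i}}$. Therefore $f_{1},\ldots,f_{m}$ together separate the points of
the fibre $Z_{y}$. As $f_{i}$ takes at most $\ell_{i}^{t}$ values on $Z_{y}$,
the monomials (\ref{monomials}) span the space of all functions on $Z_{y}$.
Choose $R$ of them, $\phi_{1},\ldots,\phi_{R}$, that are linearly independent
on $Z_{y}$. On $\Delta^{n}$,
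\[
\log|\phi_{j}\circ\tilde{\psi}|\leq L^{c_{1}}(cT^{2}+1)\leq Q,
\]
and $R=LQ^{n+1}$ lies between $c(n)Q^{n+1}$ and $e^{Q}$. Lemma \ref{aux} now
gives a function $F=\sum a_{j}\phi_{j}$, with $a_{j}\in\{-1,0,1\}$ not all
zero, such that $|F|\leq e^{-Q}$ on $\tilde{\psi}(\frac{1}{2}\Delta^{n})$. It
is a regular function on $E$, defined over $k$, of size at most
$L^{c_{1}}+\log R\leq2L^{c_{1}}$, and it does not vanish identically on $Z$.

Let $s$ and $z$ be as in (\ref{lift}). As $s\in S(T)$, we have
$\|s\|\leq\exp(T^{2})$. Hence there is a pair $(Z,\tilde{\psi})$ such that $z$
lies on $Z$ and in $\tilde{\psi}(\frac{1}{2}\Delta^{n})$. For the corresponding
function $F$, we have $\log|F(z)|\leq-L^{c_{1}+4}$. If $F(z)$ were nonzero,
(\ref{liouville}) would give $\log|F(z)|\geq-cL^{c_{1}}T^{2}$. Thus $F(z)=0$.

\emph{Descent to the base.} For a pair $(Z,\tilde{\psi})$ with function $F$,
write
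\[
\prod\nolimits_{z\in E_{s}}(X+F(z))=\sum\nolimits_{j=0}^{d}b_{j}(s)X^{j}.
\]
The $b_{j}$ are regular functions on $S$ of size at most $d(2L^{c_{1}}+1)$, and
so, by Lemma \ref{growth}, they are given by polynomials of degree at most
$cdL^{c_{1}}$. Let $j$ be the sum of the degrees of those components of
$E|Y^{\circ}$ on which $F$ vanishes identically. For $s\in Y^{\circ}$, we have
$b_{j}(s)=0$ if and only if $F$ has more than $j$ zeros on $E_{s}$. The
components of $E|Y^{\circ}$ are irreducible because $Y^{\circ}$ is smooth, and
so $b_{j}$ is not identically zero on $Y$. On the other hand, $Z$ is not one of
the components counted in $j$, and so $b_{j}(s)=0$ whenever $F$ has a zero on
$Z_{s}$.

The product of $D_{Y}$ with these polynomials $b_{j}$, one for each pair, has
the required vanishing properties. Its degree is at most
$T+cT^{2n}d^{3}L^{c_{1}}$, which is bounded by a fixed power of $T$.
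\end{proof}

\subsection{The theorem}

We now drop the condition (*).

\begin{theorem}
\label{main}Let $A$ be an abelian scheme over a variety $S$. There is a
constant $C$ with the following property. For every $T\geq2$, there is a finite
set $\mathcal{Y}$ of irreducible closed subvarieties of $S$ such that
\[
\sum\nolimits_{Y\in\mathcal{Y}}\deg Y\leq T^{C}
\]
and every point of $S(T)$ is Galois generic on some member of $\mathcal{Y}$.
\end{theorem}

\begin{proof}
We may suppose that $g\geq1$. Assume first that $A/S$ has a model satisfying
(*), and let $C_{0}$ be the constant of Proposition \ref{cut}. Put
$\mathcal{Y}_{0}=\{S\}$ and $T_{0}=\max(T,\deg S)$. Suppose that
$\mathcal{Y}_{j}$ has been defined for some $j<n$, and that it consists of
varieties of dimension $n-j$ whose degrees have sum at most $T_{j}$. Apply
Proposition \ref{cut}, with $T_{j}$ for $T$, to each $Y\in\mathcal{Y}_{j}$, and
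let $\mathcal{Y}_{j+1}$ consist of the irreducible components of the zero sets
of the resulting polynomials on the varieties $Y$. By B\'ezout's theorem, their
degrees have sum at most $T_{j+1}=T_{j}^{C_{0}+1}$. A point of $S(T)$ lying on
a member of $\mathcal{Y}_{j}$ either is Galois generic on it or lies on a
member of $\mathcal{Y}_{j+1}$. As $\mathcal{Y}_{n}$ consists of points, we can
take $\mathcal{Y}=\bigcup_{j\leq n}\mathcal{Y}_{j}$.

In the general case, the statement is obvious when $S$ is finite, and by
noetherian induction it suffices to treat the points in some nonempty open
subvariety $S_{0}$. Take $S_{0}$ to be smooth, affine, irreducible, and of
positive dimension, and let $S'\rightarrow S_{0}$ be a connected finite \'etale
covering over which $A[3]$ is constant. The abelian scheme $A_{S'}$ is
projective, and so, for a suitable embedding of $S'$, it has a model satisfying
(*). The coordinates on $S'$ are integral over $\mathcal{O}(S_{0})$, and so the
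points of $S'$ over $S_{0}\cap S(T)$ lie in $S'(cT)$. For an irreducible closed
subvariety $Y'$ of $S'$, the closure $Y$ of its image in $S$ has degree at most
$c\deg Y'$. Finally, a point that is Galois generic on $Y'$ maps to a point
that is Galois generic on $Y$, because $G_{\ell}$ is unchanged by a finite
extension of the field. Thus the theorem for $S'$ implies it for the points of
$S_{0}$.
\end{proof}

\begin{corollary}
\label{hypersurface}Assume that $S$ is irreducible. The points of $S(T)$ that
are not Galois generic on $S$ lie on a hypersurface of degree at most $T^{C}$
not containing $S$. If $S$ is open in $\mathbb{A}^{n}$, then, for $X\geq8$, at
most $X^{n-1}(\log X)^{C}$ points of $S\cap\Z^{n}$ with coordinates bounded by
$X$ fail to be Galois generic on $S$. Here $C$ depends only on $A/S$.
\end{corollary}

\begin{proof}
The points in question lie on the members $Y\neq S$ of $\mathcal{Y}$, and each
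such $Y$ lies on a hypersurface of degree at most $\deg Y$ not containing $S$.
For the second statement, take $T=\log X$, and note that a nonzero polynomial
of degree $D$ has at most $D(2X+1)^{n-1}$ integer zeros in the box.
\end{proof}

\begin{remark}
For $n\geq2$, the exponent $n-1$ cannot be lowered. This is seen by taking for
$A$ the product of the Legendre curves with parameters $x_{1}$ and $x_{2}$, and
considering the hyperplane $x_{1}=x_{2}$.
\end{remark}

\section{The Mumford--Tate conjecture}

\subsection{Statement}

For an abelian variety $B$ over $\Qal$, let $\MT(B)$ be the Mumford--Tate group
of the Hodge structure $H_{1}(B(\C),\Q)$. The \emph{Mumford--Tate conjecture}
for $B$ states that $G_{\ell}(B)=\MT(B)_{\Q_{\ell}}$ for all $\ell$.

\begin{para}
\label{known}We shall use the following known statements.
\begin{enumerate}
\item For every $\ell$, $G_{\ell}(B)\subset\MT(B)_{\Q_{\ell}}$
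(\citealt{deligne}, 2.9, 2.11).
\item The two groups have the same connected centre (\citealt{vasiu}, 1.3.1;
\citealt{uy}, 2.11).
\item If the two groups are equal for one $\ell$, then they are equal for all
$\ell$ (\citealt{lp}, 4.3).
\end{enumerate}
In particular, the conjecture holds for $B$ as soon as $G_{\ell}(B)$ contains
the derived group of $\MT(B)_{\Q_{\ell}}$ for one $\ell$.
\end{para}

\begin{para}
\label{heights}Let $\mathcal{A}_{g,3}$ be the moduli variety of principally
polarized abelian varieties of dimension $g$ with a full level $3$ structure,
embedded in projective space by the modular forms of a suitable weight $w$. Let
$A$ be the universal abelian scheme, and let $h_{F}$ denote the stable Faltings
height. Then
\[
|h(s)-w\,h_{F}(A_{s})|\leq c\log(2+h(s))
\]
for all $s\in\mathcal{A}_{g,3}(\Qal)$ (\citealt{faltings}, \S 3; \citealt{fc},
V, \S 4).
\end{para}

\subsection{The number of exceptions}

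\begin{theorem}
\label{mt}For each $g$, there is a constant $C$ with the following property.
For $T\geq2$, consider the principally polarized abelian varieties $B$ of
dimension $g$ over $\Qal$ such that $h_{F}(B)\leq T$, the field of moduli of
$B$ has degree at most $T$, and the adjoint group of $\MT(B)$ is simple over
$\Q$. The Mumford--Tate conjecture holds for all of them, with the exception of
at most $T^{C}$ isomorphism classes.
\end{theorem}

\begin{proof}
Let $S=\mathcal{A}_{g,3}$. By (\ref{heights}), each $B$ in the statement is the
fibre $A_{s}$ at a point $s$ of $S(cT)$. Let $\mathcal{Y}$ be the set provided
by Theorem \ref{main} for $cT$. The number of its members is bounded by a fixed
power of $T$. It therefore suffices to prove the conjecture for $B$ when $s$ is
Galois generic on a member $Y$ of positive dimension.

Let $M$ be the group defined in (\ref{product}), using a resolution of $Y$. It
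is a connected semisimple group over $\Q$. If it were trivial, then, by the
theorem of the fixed part, the family would become constant on a finite
covering of the resolution, which is impossible for a subvariety of positive
dimension of the moduli variety. The group $M$ is normalized by the generic
Mumford--Tate group of the family (\citealt{andre}, Theorem 1), and hence by
its subgroup $\MT(B)$. Moreover, for some $\ell$,
\[
M_{\Q_{\ell}}\subset G_{\ell}(B)\subset\MT(B)_{\Q_{\ell}}.
\]
Thus $M$ is a nontrivial connected semisimple normal subgroup of $\MT(B)$,
defined over $\Q$. As the adjoint group of $\MT(B)$ is simple, $M$ is the
derived group, and we can apply (\ref{known}).
\end{proof}

\begin{corollary}
For each $g$, there is a constant $C$ with the following property. The abelian
varieties of dimension $g$ with simple adjoint Mumford--Tate group that are
defined over a number field of degree at most $T$, have Faltings height at most
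$T$, and do not satisfy the Mumford--Tate conjecture fall into at most $T^{C}$
isogeny classes over $\Qal$.
\end{corollary}

\begin{proof}
By Zarhin's trick, $(B\times B^{\vee})^{4}$ has a principal polarization over
the field of definition of $B$. Its Faltings height is $8h_{F}(B)$. As it is
isogenous to $B^{8}$, it has the same groups $\MT$ and $G_{\ell}$ as $B$, and
it determines $B$ up to isogeny. Apply the theorem in dimension $8g$.
\end{proof}

\begin{remark}
\label{trivial}The adjoint group of $\MT(B)$ is simple whenever $\End(B)=\Z$.
To see this, note that $H_{1}(B(\C),\C)$ is then an irreducible representation
of $\MT(B)_{\C}$, and so it is a tensor product of nontrivial representations
of the simple factors of the Lie algebra. The Hodge cocharacter has only two
weights, and so it has a nonzero component in only one of these factors. But
its image in each factor of the adjoint group defined over $\Q$ is nontrivial,
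by the definition of $\MT(B)$.
\end{remark}

\begin{example}
Consider the curves $y^{2}=f(x)$, where $f\in\Z[x]$ is a separable polynomial
of degree $2g+1$ with coefficients bounded by $X\geq8$. The point of the moduli
variety defined by the Jacobian depends algebraically on $f$, and so, by
(\ref{heights}), the Jacobian has Faltings height at most $c\log X$. Therefore
the Jacobians with geometric endomorphism ring $\Z$ for which the
Mumford--Tate conjecture fails lie in at most $(\log X)^{C}$ isomorphism
classes over $\Qal$.
\end{example}

\begin{aside}
Theorem \ref{mt} without the hypothesis on the adjoint group, for all $g$, is
equivalent to the Mumford--Tate conjecture. Indeed, if $B$ is a principally
polarized counterexample, then so also is $B\times E$ for every elliptic curve
$E$ over $\Q$, and the number of these products of Faltings height at most $T$
grows exponentially with $T$.
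\end{aside}

\end{document}
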